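\documentclass[11pt,a4paper]{amsart}
\usepackage{a4wide,amssymb,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\F}{\mathrm{F}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Rips}{\mathscr{R}}
\newcommand{\Area}{\mathrm{Area}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title{On the finiteness properties of lattices in products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a lattice in a product of locally compact groups inherits the finiteness property $\F_k$ from its ambient group, provided that its projections to the products of $k$ factors have cocompact closures. For $k\ge 2$ it also inherits the Dehn function. In particular, a topologically irreducible lattice in a product of at least three compactly presented groups is finitely presented. As an application, we determine the finiteness length of an arbitrary lattice in a product of thick trees. An appendix contains the recurrence estimate which replaces reduction theory in the proofs.
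\end{abstract}

\maketitle

\section{Introduction}

\subsection{Finiteness properties}
Let $G=G_1\times\dots\times G_n$ be a product of compactly generated, second countable, locally compact groups, and let $\Gamma<G$ be a lattice. We are concerned with the problem of deciding whether $\Gamma$ is finitely presented and, more generally, which finiteness properties pass from $G$ to $\Gamma$.

Fix a word metric on $G$. For $Y\subset G$ and $s\ge 1$, let $\Rips_s(Y)$ be the integral chain complex spanned by the tuples of points of $Y$ of diameter at most $s$. The group $Y=G$ or $Y=\Gamma$ is of \textbf{type $\FP_k$} if for each $s$ there is $s'$ such that all reduced cycles of $\Rips_s(Y)$ of degree $<k$ bound in $\Rips_{s'}(Y)$. It is of \textbf{type $\F_k$} if moreover, when $k\ge2$, it is compactly presented. For $\Gamma$ these are the usual notions, by \cite{Brown} and \cite[VIII.7]{BrownBook}; for $G$ they are the compactness properties of H.~Abels and A.~Tiemeyer \cite{AT}.

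These properties are quasi-isometry invariants, so only non-uniform lattices are at issue. For $S$-arithmetic subgroups of simple algebraic groups the answer is known. In characteristic $0$ they are of type $\F_k$ for all $k$ \cite{BS}. In positive characteristic, U.~Stuhler \cite{Stuhler} proved that $\SL_2(\mathscr O_S)$ is of type $\F_{|S|-1}$ but not $\FP_{|S|}$, and the general case is the Rank Theorem of K.-U.~Bux, R.~K\"ohl and S.~Witzel \cite{BKW}, whose negative half is due to K.-U.~Bux and K.~Wortman \cite{BW}. Finite presentability is also known for most $2$-spherical Kac--Moody lattices \cite{AM}. Each of these results rests on a description of $\Gamma\backslash G$, coming from reduction theory or from a twinning. Property~(T) and its higher analogues need no such description, but they give only finite generation and finiteness over $\QQ$; see B.~Marchionna's recent work \cite{Marchionna} on twin building lattices. Understanding the finiteness properties of non-uniform lattices outside the algebraic setting is one of the problems put forward by B.~Farb, C.~Hruska and A.~Thomas \cite{FHT}.

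For $I\subset\{1,\dots,n\}$ we write $G_I=\prod_{i\in I}G_i$. Let us call $\Gamma$ \textbf{$k$-cocompact} if its projection to $G_I$ has cocompact closure whenever $|I|\le k$. This holds with $k=n-1$ if $\Gamma$ is \textbf{topologically irreducible}, that is, if it projects densely to every proper sub-product.

\begin{thm}\label{thm:main}
Let $k\ge 1$ and let $\Gamma<G$ be a $k$-cocompact lattice. Then $\Gamma$ is of type $\F_k$ (resp.\ $\FP_k$) if and only if $G$ is.

In particular, a topologically irreducible lattice in a product of $n\ge3$ compactly presented groups is finitely presented.
\end{thm}

The factors need not be simple or totally disconnected, and no form of property~(T) is assumed. Stuhler's groups show that a $k$-cocompact lattice need not inherit $\FP_{k+1}$. The hypothesis resembles the condition of virtual surjection to $k$-tuples for subgroups of products of discrete groups, which was shown to imply finite presentability for $k=2$ by M.~Bridson, J.~Howie, C.~Miller and H.~Short \cite{BHMS} and was studied for all $k$ by B.~Kuckuck \cite{Kuckuck}.

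\subsection{Isoperimetric inequalities}
A compactly presented group $Y$ has a Dehn function $\delta_Y$. We write $f\preccurlyeq g$ if $f(N)\le Kg(KN)+KN$ for some constant $K$, and $\simeq$ for the associated equivalence relation. In higher degrees, let $\|\cdot\|$ be the $\ell^1$-norm on chains. A non-decreasing function $f$ with $f(x)\ge x$ is a \textbf{filling bound in degree $d\ge2$} for $Y$ if, for each $s$, there are $s'$ and $K$ such that every $(d-1)$-cycle $z$ of $\Rips_s(Y)$ bounds a chain of $\Rips_{s'}(Y)$ of norm at most $Kf(K\|z\|)$.

M.~Bestvina, A.~Eskin and K.~Wortman \cite{BEW} obtained polynomial filling inequalities for $S$-arithmetic groups in degrees less than $|S|$; further cases are treated by R.~Sauer and J.~Weis \cite{SW}. For irreducible lattices in semi-simple Lie groups, E.~Leuzinger and R.~Young \cite{LY} proved optimal inequalities below the rank. For arbitrary products we obtain the following.

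\begin{thm}\label{thm:filling}
Let $k\ge2$ and let $\Gamma<G$ be a $k$-cocompact lattice.
\begin{enumerate}
\item If $G$ is compactly presented, then $\delta_\Gamma\simeq\delta_G$.
\item If $2\le d\le k$ and $f$ is a filling bound in degree $d$ for $G$, then $x\mapsto f(x)^{d+1}$ is one for $\Gamma$.
\end{enumerate}
\end{thm}

Assertion (i) fails for $k=1$, since $\SL_2(\ZZ[1/p])$ has exponential Dehn function \cite{Taback}. We do not claim that the exponent in (ii) is optimal.

\begin{cor}\label{cor:cat0}
Assume that $n\ge3$ and that each $G_i$ acts continuously, properly and cocompactly by isometries on a proper $\mathrm{CAT}(0)$ space. Then any topologically irreducible lattice in $G$ is of type $\F_{n-1}$, has at most quadratic Dehn function, and has polynomial filling bounds in degrees $2,\dots,n-1$.
\end{cor}

\subsection{Products of trees}
When the factors have higher rank, $k$-cocompactness is not necessary for type $\F_k$. For trees it is necessary, so that the problem has a complete solution, with no irreducibility assumption. A tree is called \textbf{thick} if all its vertices have degree at least~$3$.

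\begin{thm}\label{thm:trees}
Assume that each $G_i$ acts continuously, properly and cocompactly on a thick locally finite tree $T_i$. For any lattice $\Gamma<G$ and any $k\ge1$, the following are equivalent.
\begin{enumerate}
\item $\Gamma$ is of type $\F_k$.
\item $\Gamma$ is of type $\FP_k$ over $\QQ$.
\item $\Gamma$ acts cocompactly on $\prod_{i\in I}T_i$ whenever $|I|\le k$.
\end{enumerate}
\end{thm}

Thus a non-uniform topologically irreducible lattice on a product of $n$ thick trees is always of type $\F_{n-1}$ and not $\FP_n$, as in Stuhler's theorem. The negative half of this special case was known by work of G.~Gandini \cite{Gandini}. Non-arithmetic examples exist for every $n\ge2$ (see \ref{ss:examples}).

\medskip
Our starting point is the proof by P.-E.~Caprace and B.~R\'emy \cite{CR} that twin building lattices are undistorted. They lift a gallery from one building to the lattice by letting the second coordinate travel in a fixed apartment, so that the two coordinates stay opposite and the second one ends where it began. We replace the apartment by a trajectory of a random walk, which is run forwards and then backwards. A cell of dimension $d\le k$ in a product involves at most $k$ coordinates, and the remaining ones suffice to keep it close to $\Gamma$ on average. An induction on the distance to $\Gamma$ then removes the error. The use of random fillings followed by such an induction is inspired by \cite{LY}.

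Section~\ref{sec:lifting} states the recurrence estimate and applies it to paths. Sections~\ref{sec:homology} and~\ref{sec:dehn} deal with homological finiteness and with presentations respectively, and Section~\ref{sec:trees} with trees. The recurrence estimate is proved in Appendix~\ref{app}, which does not depend on the other proofs.

\section{Lifting paths to the thick part}\label{sec:lifting}

If $k\ge n$, a $k$-cocompact lattice is uniform, and Theorems~\ref{thm:main} and~\ref{thm:filling} follow from quasi-isometry invariance. Except in Section~\ref{sec:trees}, we therefore assume that $\Gamma$ is $k$-cocompact with $1\le k<n$. The letter $K$ denotes a constant which may change from line to line.

Let $Q_i\subset G_i$ be any open, relatively compact, symmetric, generating neighbourhood of the identity. Set $Q_I=\prod_{i\in I}Q_i$ and $Q=Q_1\times\dots\times Q_n$. The word length attached to $Q$ satisfies $|g|=\max_i|g_i|$. The \textbf{height} of $g\in G$ is
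$$h(g)=\min_{\gamma\in\Gamma}|\gamma^{-1}g|.$$
It is a $1$-Lipschitz function. The sets $X_r=\{g: h(g)\le r\}$ are the \textbf{thick parts}. The height of an edge or of a cell will always mean the largest height of its vertices. We fix a nearest point map $\pi:G\to\Gamma$.

Let $s_{i,j}$, for $1\le i\le n$ and $j\ge1$, be independent random elements, with $s_{i,j}$ uniformly distributed in $Q_i$ for the Haar measure. For $m\in\NN$ and $t=(t_1,\dots,t_n)\in\NN^n$, set
$$w_i(m)=s_{i,1}\cdots s_{i,m}\qquad\text{and}\qquad w(t)=\bigl(w_1(t_1),\dots,w_n(t_n)\bigr).$$
The following estimate is our substitute for the twinning. It is proved in Appendix~\ref{app}.

\begin{prop}\label{prop:key}
There exist constants $\lambda,a,M>1$ and an integer $L\ge1$ such that for all $g\in G$ and $t\in\NN^n$:
\begin{enumerate}
\item $\EE\,\lambda^{h(gw(t))}\le Ma^{h(g)}$;
\item $\EE\,\lambda^{h(gw(t))}\le M$, provided that $t_i\ge Lh(g)$ for all but at most $k$ indices $i$.
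\end{enumerate}
\end{prop}

Let $Z$ be the Cayley graph of $G$ for the alphabet $Q_1\sqcup\dots\sqcup Q_n$. A path in $Z$ is given by its origin and by a word $v$ in these letters and their formal inverses. The \textbf{$i$-th projection} $v_i$ is obtained by erasing the letters which do not come from $Q_i$. Two paths are \textbf{equivalent} if they have the same origin and if, for each $i$, their $i$-th projections are freely equal; they then have the same end. We write $W_i(T)$ for the word $s_{i,1}\cdots s_{i,T}$, and we set
$$\Phi_T(v)=\prod_{i=1}^n W_i(T)^{-1}\,v_i\,W_i(T).$$
For each $g\in G$, spelling the coordinates of $\pi(g)^{-1}g$ one after another and reversing gives a path $\tau_g$ from $g$ to $\pi(g)$. It has length at most $nh(g)$ and lies in $X_{h(g)}$.

\begin{lem}\label{lem:paths}
For every sufficiently large $r$ there is $K$ such that any path of length $N$ with both endpoints in $X_r$ is equivalent to a path in $X_r$ of length at most $KN$.
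\end{lem}

\begin{proof}
Consider first a path of length $N\ge1$ from $\gamma\in\Gamma$ to $\gamma'\in\Gamma$, with word $v$. Let $T=LN$ and $V=W_1(T)\cdots W_n(T)$. The word $V\Phi_T(v)V^{-1}$ defines an equivalent path, of length $4nT+N$. Each of its vertices has the form $gw(t)$, where $g$ and $t$ are not random. Either $g\in\{\gamma,\gamma'\}$, or else $h(g)\le N$ and $t_i=T$ for all but at most one index. By Proposition~\ref{prop:key}(ii), some outcome gives an equivalent path $e_1\cdots e_l$ with
\begin{equation}\label{eq:detour}
\sum_j\lambda^{h(e_j)}\le K_1N,
\end{equation}
where $K_1$ is independent of the path.

For an edge $e$ from $g$ to $g'$, let $\bar e=\tau_g^{-1}e\tau_{g'}$. Choose $r_*$ such that $K_1(2nm+1)<\lambda^m$ for all $m>r_*$, and let $K_2=2nr_*+1$. We claim that $\bar e$ is equivalent to a path in $X_{r_*}$ of length at most $K_2\lambda^{h(e)}$. If $h(e)\le r_*$, then $\bar e$ itself will do. Otherwise \eqref{eq:detour} shows that $\bar e$ is equivalent to a path $e_1\cdots e_l$, hence to $\bar e_1\cdots\bar e_l$, with $\sum_j\lambda^{h(e_j)}<\lambda^{h(e)}$. The claim follows by induction on $h(e)$.

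The claim and \eqref{eq:detour} prove the lemma for paths with endpoints in $\Gamma$. For $r\ge r_*$, the general case reduces to this one by means of the paths $\tau_g$ with $g\in X_r$.
\end{proof}

\section{Homological finiteness properties}\label{sec:homology}

We now lift chains in the same way, using cells which are products of simplices.

\subsection{A complex of product cells}
Let $C=\Rips_1(G_1)\otimes\dots\otimes\Rips_1(G_n)$. It has a basis of \textbf{cells} $\sigma=\sigma_1\otimes\dots\otimes\sigma_n$, where $\sigma_i$ is a tuple in $G_i$. The vertices of $\sigma$ are the points $g$ such that $g_i$ is an entry of $\sigma_i$ for each $i$; any two of them are at distance at most $1$. For a chain $c=\sum m_\sigma\sigma$, let $h(c)$ be the largest height of a cell occurring in $c$, and let
$$\|c\|_\lambda=\sum_\sigma|m_\sigma|\,\lambda^{h(\sigma)}.$$
The cells of height at most $r$ span a subcomplex $C^r$.

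\begin{lem}\label{lem:step}
Let $1\le d\le k$ and $r\ge0$. There is $K$ with the following property. If $c\in C_d$ satisfies $\partial c\in C^r$ and $h(c)\le H$ for an integer $H\ge1$, then there exists $b\in C_{d+1}$ with
$$h(b)\le KH,\qquad \|b\|\le KH^{d+1}\|c\|,\qquad \|c+\partial b\|_\lambda\le KH^d\|c\|.$$
\end{lem}

\begin{proof}
Let $T=LH$. Define a map $\eta_i$ of degree $1$ on $\Rips_1(G_i)$ by
$$\eta_i(x)=\sum_{m=0}^{T-1}\bigl(xw_i(m),\,xw_i(m+1)\bigr)$$
on vertices, and by $0$ in positive degrees. The chain map $\varphi_i=1+\partial\eta_i+\eta_i\partial$ sends a vertex $x$ to $xw_i(T)$ and an edge $(x,y)$ to $(x,y)+\eta_i(y)-\eta_i(x)$. It is the identity in degrees $\ge2$. With the usual sign rule, set
$$\varphi=\varphi_1\otimes\dots\otimes\varphi_n,\qquad
\eta=\sum_{i=1}^n\varphi_1\otimes\dots\otimes\varphi_{i-1}\otimes\eta_i\otimes1\otimes\dots\otimes1.$$
Then $\varphi=1+\partial\eta+\eta\partial$.

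Let $\sigma$ be a cell of dimension $j$. These formulas express $\varphi\sigma$ as a signed sum of at most $(2T+1)^j$ cells, and $\eta\sigma$ as a signed sum of at most $n(2T+1)^{j+1}$ cells. All their vertices have the form $gw(t)$, where $g$ is a vertex of $\sigma$ and $t\in\{0,\dots,T\}^n$, neither being random. In the case of $\varphi\sigma$ we have $t_i=T$ whenever $\sigma_i$ is a vertex, hence for all but at most $j$ indices.

Take $b=\eta c$. The first two inequalities hold for every outcome, and $c+\partial b=\varphi c-\eta\partial c$. Since $d\le k$, Proposition~\ref{prop:key}(ii) gives
$$\EE\|\varphi c\|_\lambda\le\lambda M(2T+1)^d\|c\|.$$
Since $\partial c\in C^r$, Proposition~\ref{prop:key}(i) gives
$$\EE\|\eta\partial c\|_\lambda\le\lambda Ma^r\,n(2T+1)^d\|\partial c\|.$$
As $\|\partial c\|\le2d\|c\|$, the third inequality holds for some outcome.
\end{proof}

\subsection{Deformation to the thick part}

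\begin{prop}\label{prop:deform}
For each $r\ge0$ there exist $R\ge r$ and homomorphisms $D:C_j\to C_{j+1}$, for $0\le j\le k$, such that:
\begin{enumerate}
\item $D$ vanishes on $C^r$;
\item $\rho=1+\partial D+D\partial$ maps $C_j$ into $C^R$;
\item $\|D\sigma\|$ and $h(D\sigma)$ are bounded by a polynomial in $h(\sigma)$.
\end{enumerate}
\end{prop}

\begin{proof}
We argue by induction on the degree. In degree $0$, set $Dg=0$ if $h(g)\le r$, and otherwise let $Dg$ be the $1$-chain defined by $\tau_g$.

Let $1\le d\le k$ and assume that $D$ is defined in degrees $<d$, with constant $R'$. For a $d$-cell $\sigma$, put $\bar\sigma=\sigma+D\partial\sigma$. Then $\partial\bar\sigma=\rho\partial\sigma\in C^{R'}$, and the norm and height of $\bar\sigma$ are polynomially bounded in $h(\sigma)$. Lemma~\ref{lem:step} provides chains $b_\sigma$ and $c_\sigma=\bar\sigma+\partial b_\sigma$ such that
$$\max\bigl\{h(b_\sigma),\ \|b_\sigma\|,\ \|c_\sigma\|_\lambda\bigr\}\le p(h(\sigma)),$$
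for a fixed polynomial $p$ with non-negative coefficients. Choose $R_0\ge r$ such that $2p(m)<\lambda^m$ for all $m>R_0$. If $h(\sigma)>R_0$, then all cells of $c_\sigma$ are lower than $\sigma$. We may thus define, by induction on the height,
$$D\sigma=0\quad\text{if }h(\sigma)\le R_0,\qquad\qquad D\sigma=b_\sigma+Dc_\sigma\quad\text{if }h(\sigma)>R_0.$$
Assertion (i) is clear. The same induction gives $h(D\sigma)\le p(h(\sigma))$. It also gives $\|D\sigma\|\le\lambda^{h(\sigma)}$, because for $h(\sigma)>R_0$ we have
$$\|D\sigma\|\le\|b_\sigma\|+\|c_\sigma\|_\lambda\le2p(h(\sigma))<\lambda^{h(\sigma)}.$$
This last line proves (iii) as well.

Choose $R\ge R'$ so large that $C^R$ contains $D(C^{R'}_{d-1})$ and all $\bar\sigma$ with $h(\sigma)\le R_0$. If $h(\sigma)\le R_0$, then $\rho\sigma=\bar\sigma\in C^R$. Otherwise
$$\rho\sigma=\bar\sigma+\partial b_\sigma+\partial Dc_\sigma=c_\sigma+\partial Dc_\sigma=\rho c_\sigma-D\partial c_\sigma .$$
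Here $\rho c_\sigma\in C^R$ by induction on the height, and $\partial c_\sigma=\partial\bar\sigma\in C^{R'}$. This proves (ii).
\end{proof}

\subsection{Proof of the homological statements}\label{ss:FP}
The assertion of Theorem~\ref{thm:main} on type $\FP_k$ and Theorem~\ref{thm:filling}(ii) both follow from the next proposition: its first part passes from $G$ to $\Gamma$, and its second part from $\Gamma$ to $G$.

\begin{prop}
For each $s\ge1$ there are $s'$ and $K$ such that the following hold for $1\le d\le k$.
\begin{enumerate}
\item If $z\in\Rips_s(\Gamma)$ is the boundary of a $d$-chain $c\in\Rips_s(G)$, then it bounds a chain of $\Rips_{s'}(\Gamma)$ of norm at most $K\|c\|^{d+1}$.
\item Every $(d-1)$-cycle of $\Rips_s(G)$ is homologous in $\Rips_{s'}(G)$ to a cycle of $\Rips_{s'}(\Gamma)$.
\end{enumerate}
\end{prop}

\begin{proof}
The sets $Q_i$ were arbitrary, so after replacing them by powers we may assume $s=1$. Then $\Rips_1(G)$ is the chain complex of a product of $n$ simplicial sets. The Eilenberg--Zilber theorem gives natural chain maps $A:\Rips_1(G)\to C$ and $B:C\to\Rips_1(G)$, and a natural homotopy $E$ with $1-BA=\partial E+E\partial$. By naturality, these maps are bounded for $\|\cdot\|$ in each degree and raise heights by at most $1$. Apply Proposition~\ref{prop:deform} with $r=1$, and let $s'=2R+3$. The map $\pi$ induces a chain map $\Rips_1(X_{R+1})\to\Rips_{s'}(\Gamma)$, which does not increase norms and fixes $\Rips_1(\Gamma)$.

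(i) We may assume $z\ne0$. The cycle $Az\in C^1$ bounds $Ac$. Split the support of $Ac$ into connected components, two cells being adjacent if they share a vertex. A component containing no vertex of $Az$ carries a cycle, and we discard it. What remains is a chain with boundary $Az$, norm at most $\|Ac\|$ and height at most $1+\|Ac\|$. Lemma~\ref{lem:step} then gives $c'$ with $\partial c'=Az$ and $\|c'\|_\lambda\le K\|c\|^{d+1}$. By Proposition~\ref{prop:deform}, the chain $\rho c'\in C^R$ has boundary $Az$ and norm at most $K\|c'\|_\lambda$. Hence $\pi(B\rho c'+Ez)$ is the required chain.

(ii) A cycle $z$ is homologous to $BAz$, hence to $B\rho Az\in\Rips_1(X_{R+1})$. The prism homotopy shows that the latter is homologous in $\Rips_{s'}(G)$ to its image under $\pi$.
\end{proof}

\section{Presentations and Dehn functions}\label{sec:dehn}

In this section we assume $k\ge2$. We say that a loop is \textbf{filled} by a list of loops if it is freely equal to a product of conjugates of those loops or their inverses; the conjugating paths are arbitrary.

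\subsection{Comparison of Cayley graphs}\label{ss:compare}
Applying $\pi$ to the paths given by Lemma~\ref{lem:paths}, we see that $\Gamma$ has a finite generating set. Let $Z_\Gamma$ be the corresponding Cayley graph. Spelling each generator as a word defines a map $\iota$ from paths of $Z_\Gamma$ to paths of $Z$. Fix $r$ so large that Lemma~\ref{lem:paths} applies and that $\iota$ takes its values in $X_r$. We also extend $\pi$ to paths, by sending each edge of $Z$ to a geodesic of $Z_\Gamma$. Since $\Gamma$ is discrete, edges of bounded height go to paths of bounded length. Consequently:

\smallskip
$(*)$\quad A loop $\ell$ of length $N$ in $Z_\Gamma$ is filled by $\pi\iota\ell$ and $N$ loops of bounded length. A loop $\ell$ of length $N$ in $X_r$ is filled by $\iota\pi\ell$ and $N$ loops of bounded length.
\smallskip

We shall also need a retraction $\varrho$ from paths of $Z$ to paths in $X_r$, compatible with products and inverses. Let $\tau'_g$ be trivial if $g\in X_r$, and equal to $\tau_g$ otherwise. For an edge $e$ from $g$ to $g'$, let $\varrho e=e$ if $h(e)\le r$. Otherwise use Lemma~\ref{lem:paths} to choose a path $\varrho e$ in $X_r$ which is equivalent to $(\tau'_g)^{-1}e\tau'_{g'}$ and has length at most $Kh(e)$.

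\subsection{Lifting discs}\label{ss:discs}
Assume that $G$, and hence each $G_i$, is compactly presented. We choose $Q_i$ so large that $G_i$ is presented by $Q_i$ and the relations of length at most $3$ (see \cite[Chapters 7 and 8]{CH}). Adding the commutators of letters from distinct factors gives a presentation of $G$. A \textbf{cell} now means a loop of $Z$ labelled by one of these relators.

For a loop $\ell$ with word $u$, let $\Area_\lambda(\ell)$ be the least value of $\sum_j\lambda^{h(\sigma_j)}$ over all lists of cells $(\sigma_j)$ which fill $\ell$. Let $\alpha(\ell)$ be the sum over $i$ of the area of $u_i$ in the presentation of $G_i$. It is unchanged by conjugation and by equivalence.

\begin{lem}\label{lem:discs}
There is $K$ such that every loop $\ell$ of length $N$ in $X_r$ satisfies
$$\Area_\lambda(\ell)\le K\bigl(N^2+\alpha(\ell)\bigr).$$
\end{lem}

\begin{proof}
We construct a random filling and bound its expected weight. Let $u$ be the word of $\ell$ and let $N\le2^q<2N$. By successive halving, cut $u$ for each $0\le m\le q$ into $2^{q-m}$ possibly empty subwords of length at most $2^m$, said to be of level $m$. Set $T_m=L(r+2)2^m$ and
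$$V_0=W_1(T_0)\cdots W_n(T_0),\qquad U_m=\prod_{i=1}^n s_{i,T_m+1}\cdots s_{i,T_{m+1}},\qquad V_{m+1}=V_mU_m.$$
For a subword $v$ of level $m$, the word $\Delta_m(v)=V_m\Phi_{T_m}(v)V_m^{-1}$, read from the origin of $v$, is a path equivalent to $v$. The loop $\ell$ is filled by the loops of the following three kinds.

\smallskip
\emph{The loops $v\Delta_0(v)^{-1}$, for $v$ of level $0$.} They have bounded length, bounded height and freely trivial projections. Filling them by commutators costs at most $KN$ in total.

\smallskip
\emph{The loops $\Delta_m(v')\Delta_m(v'')\Delta_{m+1}(v)^{-1}$, for $v=v'v''$ of level $m+1$.} Such a loop is freely conjugate, by $V_m$, to
$$\Phi_{T_m}(v')\,\Phi_{T_m}(v'')\,U_m\,\Phi_{T_{m+1}}(v)^{-1}\,U_m^{-1}.$$
This is a product of $5n$ blocks, each of length at most $K2^m$ and written in a single alphabet $Q_i$. Sort the blocks according to $i$, by at most $(5n)^2$ exchanges of adjacent blocks from distinct alphabets. The sorted word is freely trivial. Each exchange is a rectangle of at most $K4^m$ commutator cells.

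A vertex of such a rectangle has the form $gw(t)$, with $g$ and $t$ not random, where each $g_i$ is the $i$-th coordinate of some vertex of the subpath $v$ of $\ell$. Thus $h(g)\le r+2^{m+1}\le T_m/L$. Apart from the two coordinates which vary in the rectangle, every coordinate is at an endpoint of a block, and there $t_i\in\{T_m,T_{m+1}\}$. Since $k\ge2$, Proposition~\ref{prop:key}(ii) shows that each cell has expected weight at most $\lambda M$. The expected total for these loops is at most $K\sum_{m<q}2^{q-m}4^m\le KN^2$.

\smallskip
\emph{The loop $\Delta_q(u)$.} Let $g$ be the origin of $\ell$. This loop is filled by $n$ loops $\ell_1,\dots,\ell_n$, where $\ell_i$ is the word $u_i$ read from the point with coordinates $g_i$ and $g_jw_j(T_q)$ for $j\ne i$. By symmetry it suffices to treat $\ell_1$.

Let $\beta(m)=(g_jw_j(m))_{j\ge2}$. These points lie on the infinite path with word $s_{2,1}\cdots s_{n,1}s_{2,2}\cdots s_{n,2}\cdots$, which we also call $\beta$. For $x\in G_1$ set
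$$m(x)=\max\{T_q,\ Lh(x,g_2,\dots,g_n)\},\qquad \tilde x=\bigl(x,\beta(m(x))\bigr).$$
Then $\EE\lambda^{h(\tilde x)}\le M$ by Proposition~\ref{prop:key}(ii). Lift an edge from $x$ to $xs$, with $s\in Q_1$, to the path from $\tilde x$ to $\widetilde{xs}$ which reads $s$ and then follows $\beta$, forwards or backwards, from $\beta(m(x))$ to $\beta(m(xs))$. This path has length at most $1+nL$. Extend the lift to products and inverses of edges.

Along the loop $u_1$ based at $g_1$ we have $m(x)=T_q$, because $T_q\ge L(r+N)$. Its lift is therefore $\ell_1$. Fix a least area filling of $u_1$ in $G_1$; the lifts of its relators fill $\ell_1$. The lift of a relator based at $x$ has bounded length, its first projection is that relator, and its other projections are freely trivial. It is thus filled by boundedly many cells at bounded distance from $\tilde x$. Hence $\ell_1$ has a filling of expected weight at most $K\alpha(\ell)$.
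\end{proof}

\begin{prop}\label{prop:upper}
If $G$ is compactly presented, then $\Gamma$ is finitely presented and $\delta_\Gamma(N)\preccurlyeq N^2+\sum_i\delta_{G_i}(N)$.
\end{prop}

\begin{proof}
Let $\sigma$ be a cell. The loop $\varrho\sigma$ lies in $X_r$ and has length at most $K(h(\sigma)+1)$. It is equivalent to a conjugate of $\sigma$, so $\alpha(\varrho\sigma)\le1$. Lemma~\ref{lem:discs} gives
$$\Area_\lambda(\varrho\sigma)\le K_3(h(\sigma)+1)^2$$
for a constant $K_3$. Choose an integer $R$ with $K_3(m+1)^2<\lambda^m$ for all $m>R$, and let $K_4=\lambda^{R+1}$. Call a cell \emph{low} if its height is at most $R$. We claim that $\varrho\sigma$ is filled by at most $K_4\lambda^{h(\sigma)}$ low cells.

If $h(\sigma)\le R$, then $\Area_\lambda(\varrho\sigma)<\lambda^{R+1}$, so an optimal filling consists of fewer than $K_4$ cells, all low. If $h(\sigma)>R$, then $\varrho\sigma$ is filled by cells $\sigma_j$ with $\sum_j\lambda^{h(\sigma_j)}<\lambda^{h(\sigma)}$. Since $\varrho$ fixes the loop $\varrho\sigma$, this loop is also filled by the $\varrho\sigma_j$. The claim follows by induction on the height.

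Now let $\ell$ be a loop of length $N$ in $Z_\Gamma$. Apply $\varrho$ to an optimal filling of $\iota\ell$. By the claim and Lemma~\ref{lem:discs}, the loop $\iota\ell$ is filled by at most
$$K_4\Area_\lambda(\iota\ell)\le K\Bigl(N^2+\sum_i\delta_{G_i}(KN)\Bigr)$$
low cells. Their images under $\pi$ have bounded length, and we conclude by $(*)$.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In view of \ref{ss:FP} and Proposition~\ref{prop:upper}, it remains to show that $G$ is compactly presented if $\Gamma$ is finitely presented. In that case $(*)$ yields:

\smallskip
$(**)$\quad Any loop of length $N$ in $X_r$ is filled by at most $N+\delta_\Gamma(KN)$ loops of bounded length.
\smallskip

\noindent Let $v$ be a relation of length $N$ in the alphabet $Q_i$, read from $1$. By Lemma~\ref{lem:paths} it is equivalent to a loop in $X_r$ of length at most $KN$. Apply $(**)$ to that loop and take $i$-th projections. We find that $v$ is a product of at most $KN+\delta_\Gamma(KN)$ conjugates of relations of bounded length. Hence $G_i$ is compactly presented, and moreover $\delta_{G_i}\preccurlyeq\delta_\Gamma$.
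\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:filling}]
Assertion (ii) was obtained in \ref{ss:FP}. For (i) we may assume that $\Gamma$ is non-uniform. Being $1$-cocompact, it then requires at least two non-compact factors, say $G_1$ and $G_2$.

For a loop $\ell$ of $Z$, let $\omega(\ell)$ be the signed area of the polygon traced in $\RR^2$ by $(|g_1|,|g_2|)$ as $g$ runs along $\ell$. This quantity is additive, is invariant under conjugation and free reduction, and is at most the square of the length in absolute value. If $v_1$ and $v_2$ are geodesic words of length $N$ in $Q_1$ and $Q_2$, then their commutator, read from a point with $g_1=g_2=1$, has $|\omega|=N^2$. Hence $N^2\preccurlyeq\delta_G$. Sorting letters and projecting to the factors, we obtain
$$\delta_G(N)\simeq N^2+\sum_i\delta_{G_i}(N).$$
By Proposition~\ref{prop:upper} and the previous proof, we need only check that $N^2\preccurlyeq\delta_\Gamma$.

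Let $\ell$ be the above commutator, read from $w(0,0,LN,\dots,LN)$. By Proposition~\ref{prop:key}(ii), for some outcome its edges $e$ satisfy $\sum_e\lambda^{h(e)}\le KN$. Then $\varrho\ell$ is a loop in $X_r$ of length at most $KN$. It differs from a conjugate of $\ell$ by one loop of length at most $K(h(e)+1)$ for each edge $e$, so
$$|\omega(\varrho\ell)-\omega(\ell)|\le K\sum_e(h(e)+1)^2\le KN.$$
Finally $(**)$ gives $N^2-KN\le|\omega(\varrho\ell)|\le KN+K\delta_\Gamma(KN)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cat0}]
The group $G$ is quasi-isometric to a $\mathrm{CAT}(0)$ space. Coning loops, and connected components of cycles, along geodesics shows that $G$ is compactly presented with at most quadratic Dehn function, and that $x^2$ is a filling bound for $G$ in every degree. Theorems~\ref{thm:main} and~\ref{thm:filling} apply with $k=n-1$.
\end{proof}

\section{Lattices in products of trees}\label{sec:trees}

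\subsection{Necessity of cocompactness}
The remaining implication uses von Neumann dimension, for which we refer to \cite[Chapter~1]{Lueck}. The approximation below is in the spirit of D.~Gaboriau's work \cite{Gaboriau}.

\begin{proof}[Proof of Theorem~\ref{thm:trees}]
The group $G$ is of type $\F_k$, and (iii) says that $\Gamma$ is $k$-cocompact. So (iii) implies (i) by Theorem~\ref{thm:main}, and (i) clearly implies (ii).

Assume (ii), and suppose that $\Gamma$ is not cocompact on $Y=\prod_{i\in I}T_i$, where $m=|I|\le k$. Passing to subgroups of finite index, we may assume that each $G_i$ preserves the bipartition of $T_i$. The cubes of $Y$ can then be oriented invariantly. Let $\mathscr C$ be the set of $m$-cubes.

Let $U$ be a compact open subgroup of $\prod_{i\notin I}G_i$ and let $\Lambda=\Gamma\cap(G_I\times U)$. This is a lattice in $G_I\times U$. It therefore acts on $Y$ with finite stabilizers, and
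\begin{equation}\label{eq:covol}
\sum_{c\in\Lambda\backslash\mathscr C}|\Lambda_c|^{-1}<\infty.
\end{equation}

Take a free resolution $F_*$ of $\QQ$ over $\QQ\Gamma$ with $F_m$ finitely generated, and a $\Gamma$-equivariant augmentation-preserving chain map $f:F_*\to C_*(Y;\QQ)$. Since $\Gamma\backslash\mathscr C$ is infinite, there is a cube $c_0\in\mathscr C$ which occurs in no chain of $f(F_m)$. Over $\QQ\Lambda$ the complex $C_*(Y;\QQ)$ is a projective resolution of $\QQ$. Hence there are a $\Lambda$-equivariant chain map $f':C_*(Y;\QQ)\to F_*$ and a $\Lambda$-equivariant homotopy $\xi$ between $ff'$ and the identity. As $\dim Y=m$, we have $1-ff'=\xi\partial$ in degree $m$. Thus for every finite $m$-chain $z$,
\begin{equation}\label{eq:coeff}
z(c_0)=(\xi\partial z)(c_0).
\end{equation}

Let $\mathscr H\subset\ell^2(\mathscr C)$ be the space of square-summable cycles. Write $\mathscr C$ as an increasing union of sets $\mathscr C_j$, each consisting of finitely many $\Lambda$-orbits, and let $\mathscr H_j=\mathscr H\cap\ell^2(\mathscr C_j)$. The operator $\partial$ is $\ell^2$-bounded. So is the restriction of $\xi$ to chains supported on the faces of the cubes of $\mathscr C_j$, because these faces form finitely many orbits and stabilizers are finite. Hence \eqref{eq:coeff} extends to $\ell^2(\mathscr C_j)$, and all elements of $\mathscr H_j$ vanish at $c_0$.

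The orthogonal complement of $\mathscr H_j$ in $\mathscr H$ injects into $\ell^2(\mathscr C\setminus\mathscr C_j)$ by restriction. Its $\Lambda$-dimension is thus bounded by a tail of the series \eqref{eq:covol}. It follows that $\bigcup_j\mathscr H_j$ is dense in $\mathscr H$, so all elements of $\mathscr H$ vanish at $c_0$.

However, in a thick tree, a unit flow through a given edge which splits evenly at each further vertex, on both sides, is a square-summable $1$-cycle. The product of $m$ such flows is an element of $\mathscr H$ which does not vanish at $c_0$. This contradiction proves (iii).
\end{proof}

\subsection{A remark on non-arithmetic examples}\label{ss:examples}
Let $S$ be a set of $n\ge2$ places of a global function field, and let $H_1,\dots,H_n$ be the groups $\SL_2$ over the corresponding completions. By strong approximation, the non-uniform lattice $\SL_2(\mathscr O_S)<\prod H_i$ is topologically irreducible. Let $H_i$ act continuously, properly and cocompactly on a connected locally finite graph $Y_i$ which has all degrees at least $3$ and is not a tree. Lifting this action to the universal cover $T_i$ gives an extension $G_i$ of $H_i$ by the discrete group $\pi_1(Y_i)$.

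The preimage $\Gamma$ of $\SL_2(\mathscr O_S)$ in $\prod G_i$ is again a non-uniform topologically irreducible lattice. It has the infinite normal subgroup $\prod\pi_1(Y_i)$ of infinite index, so by Margulis' normal subgroup theorem it is not an irreducible $S$-arithmetic lattice of higher rank. By our results it is of type $\F_{n-1}$ but not $\FP_n$, and its Dehn function is quadratic if $n\ge3$.

\appendix
\section{Recurrence of random walks on sub-products}\label{app}

We prove Proposition~\ref{prop:key}. For semi-simple Lie groups, recurrence estimates of this kind are due to A.~Eskin and G.~Margulis \cite{EM}. That a product structure can force a spectral gap is a theme of U.~Bader, T.~Gelander and A.~Levit \cite{BGL}, under different hypotheses. Our argument borrows the choice of a least expanding subset from G.~Petridis' proof of Pl\"unnecke's inequality \cite{Petridis}, which was adapted to measure-preserving actions in \cite{BF}.

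\subsection{Averaging operators}
The group $G$ acts on the right on $\Omega=\Gamma\backslash G$, preserving a probability measure $\mu$. Let $o$ be the base point. The height descends to $\Omega$, and for $r\ge1$ the set $\Omega_r=\{h\le r\}=oQ^r$ is open and relatively compact. We say that a Borel set \textbf{avoids} $\Omega_r$ if it meets it in a null set. Invariance of sets is also understood up to null sets.

Call $J\subset\{1,\dots,n\}$ \textbf{large} if $|J|\ge n-k$. Since $\Gamma$ is $k$-cocompact, there is $r_0\ge1$ such that $\Omega=\Omega_{r_0}G_J$ for every large $J$.

As $G$ has a lattice, each $G_i$ is unimodular. Give $Q_i$ Haar measure $1$ and set
$$P_Jf(x)=\int_{Q_J}f(xs)\dd s,\qquad P=P_{\{1,\dots,n\}}.$$
These operators are commuting self-adjoint contractions of $L^2(\Omega)$, and $P_J=\prod_{j\in J}P_{\{j\}}$.

\begin{lem}\label{lem:density}
There is $a>1$ such that $Pf(x)\le a^{h(x)+1}\int f\dd\mu$ for all Borel $f\ge0$ and all $x\in\Omega$.
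\end{lem}

\begin{proof}
For $y\in xQ$ we have $Pf(x)\le\int_{Q^2}f(ys)\dd s$. Integrating over $y$ gives
$$\mu(xQ)\,Pf(x)\le\mathrm{vol}(Q^2)\int f\dd\mu.$$
Choose a finite set $F$ with $Q^2\subset QF$. Then $oQ\subset xQ^{h(x)+1}\subset xQF^{h(x)}$, whence $\mu(xQ)\ge\mu(oQ)|F|^{-h(x)}$.
\end{proof}

For a Borel set $A\subset\Omega$, the function $\psi_A(s)=\mu(A\setminus As)=\frac12\mu(A\triangle As)$ is continuous, symmetric and subadditive on $G$. We set
$$b_J(A)=\int_{Q_J}\psi_A(s)\dd s=\bigl\langle(1-P_J)\one_A,\one_A\bigr\rangle.$$

\begin{lem}\label{lem:boundary}
There is $\kappa\ge1$ such that for every large $J$ and every Borel set $A$:
\begin{enumerate}
\item $\psi_A(s)\le\kappa\, b_J(A)$ for all $s\in Q_J$;
\item if $A$ avoids $\Omega_{r_0}$, then $\mu(A\cap\Omega_{r_0+3})\le\kappa\, b_J(A)$.
\end{enumerate}
\end{lem}

\begin{proof}
Integrate $\psi_A(s)\le\psi_A(u)+\psi_A(s^{-1}u)$ over $u\in Q_J\cap sQ_J$. This gives $\mathrm{vol}(Q_J\cap sQ_J)\,\psi_A(s)\le2b_J(A)$. The volume is continuous and positive for $s$ in the compact closure of $Q_J$, and (i) follows.

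For (ii), cover the closure of $\Omega_{r_0+3}$ by finitely many sets $\Omega_{r_0}g$ with $g\in G_J$. Since $Ag$ meets $\Omega_{r_0}g$ in a null set, we have $\mu(A\cap\Omega_{r_0}g)\le\psi_A(g)\le|g|\sup_{Q_J}\psi_A$. Now use (i) and enlarge $\kappa$.
\end{proof}

\subsection{Expansion outside a compact set}
Let $\eps_0=(8\kappa a^{r_0+3})^{-1}$. The next lemma shows that a set which lies far out and is almost invariant under $G_J$ can be made invariant under the other factors.

\begin{lem}\label{lem:spread}
Let $J$ be large, with complement $I$. Let $I'\subset\{1,\dots,n\}$ and $0<\eps\le\eps_0$. Suppose that $B$ is $G_{I'}$-invariant, avoids $\Omega_{r_0+2}$ and satisfies $b_J(B)<\eps\mu(B)$. Then there is a $G_{I\cup I'}$-invariant set $A$ of positive measure which avoids $\Omega_{r_0+2}$ and satisfies $b_J(A)\le\eps\mu(A)$.
\end{lem}

\begin{proof}
All sets considered below, other than the $\Omega_r$ and their intersections with them, are $G_{I'}$-invariant Borel sets. Since $G_{I'}$ is normal, this invariance is preserved by translations and by the averaging operators.

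Let $\mathscr E(A)=b_J(A)-\eps\mu(A)$. This functional is continuous for the distance $\mu(A\triangle A')$. It is invariant under translation by $G_I$, because $G_I$ commutes with $G_J$. Like each function $A\mapsto\mu(A\setminus As)$, it is submodular:
$$\mathscr E(A\cup A')+\mathscr E(A\cap A')\le\mathscr E(A)+\mathscr E(A').$$
Call $A$ \emph{tight} if $\mathscr E(A)\le\mathscr E(A')$ for all $A'\subset A$. Taking $A'=\varnothing$ shows that a tight set satisfies $b_J(A)\le\eps\mu(A)$. We record three facts.

\smallskip
(a) \emph{The set $B$ contains a tight set of positive measure.} Let $e<0$ be the infimum of $\mathscr E$ on subsets of $B$, and choose $A_j\subset B$ with $\mathscr E(A_j)\le e+2^{-j}$. Submodularity and continuity give $\mathscr E(\bigcup_{j\ge l}A_j)\le e+2^{1-l}$. Hence $\limsup A_j$ attains the infimum.

\smallskip
(b) \emph{A countable union of tight sets is tight.} If $A$ is tight, submodularity gives $\mathscr E(A'\cup A)\le\mathscr E(A')$ for every $A'$. Starting from any subset $A'$ of the union, add the tight sets one at a time and pass to the limit.

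\smallskip
(c) \emph{If $A$ is tight, then $P_J\one_A\ge1/4$ almost everywhere on $A$.} For $A'\subset A$, expanding the quadratic form gives
$$0\le\mathscr E(A\setminus A')-\mathscr E(A)\le2\int_{A'}P_J\one_A\dd\mu-(1-\eps)\mu(A').$$
Since $\eps\le1/2$, the set $A'=A\cap\{P_J\one_A<1/4\}$ must be null.

\smallskip
Let $\Theta$ be a countable dense subset of $Q_I$ containing $1$. If $A$ is tight, then so is $A\Theta$, by (b). By continuity, $As\setminus A\Theta$ is null for every $s\in Q_I$. Therefore $P_I\one_{A\Theta}\ge\one_A$ almost everywhere.

We claim that if a tight set $A$ avoids $\Omega_{r_0+2}$, then so does $A'=A\Theta$. The set $A''=A'\Theta$ is tight and avoids $\Omega_{r_0}$. By Lemma~\ref{lem:boundary}(ii), $\mu(A''\cap\Omega_{r_0+3})\le\kappa\eps$. For $x\in\Omega_{r_0+2}$ we have $xQ\subset\Omega_{r_0+3}$, so Lemma~\ref{lem:density} gives
$$P\one_{A''}(x)\le a^{r_0+3}\kappa\eps\le1/8.$$
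On the other hand, by (c), almost everywhere on $A'$ we have
$$P\one_{A''}=P_JP_I\one_{A''}\ge P_J\one_{A'}\ge1/4.$$
This proves the claim.

Take $A_0\subset B$ as in (a). The set $A=\bigcup_{m\ge0}A_0\Theta^m$ is tight and avoids $\Omega_{r_0+2}$. It is invariant under $Q_I$, hence under $G_I$.
\end{proof}

\begin{lem}\label{lem:gap}
There is $\theta\in(0,1)$ such that $\|P_Jf\|_2\le\theta\|f\|_2$ for every large $J$ and every $f\in L^2(\Omega)$ which vanishes on $\Omega_{r_0+3}$.
\end{lem}

\begin{proof}
Let $\eps=\eps_0(2\kappa)^{-n}$. We first show that $b_J(B)\ge\eps\mu(B)$ whenever $B$ avoids $\Omega_{r_0+2}$. Otherwise Lemma~\ref{lem:spread}, with $I'=\varnothing$, gives a set $A_0$ which is invariant under the factors outside $J$. By Lemma~\ref{lem:boundary}(i), $\psi_{A_0}\le\kappa\eps\mu(A_0)$ on all of $Q$. Hence $b_{J'}(A_0)<2\kappa\eps\mu(A_0)$ for every $J'$.

The complement of a singleton is large. We may therefore repeat this step for $i=1,\dots,n$, using the complement of $\{i\}$, the set $I'=\{1,\dots,i-1\}$ and the parameter $(2\kappa)^i\eps$. We end with a $G$-invariant set of positive measure which avoids $\Omega_{r_0}$. This is impossible, since countably many translates of $\Omega_{r_0}$ cover $\Omega$.

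The rest is Cheeger's argument. Let $f\ge0$ vanish on $\Omega_{r_0+2}$. Using the sets $\{f^2>u\}$ and then the Cauchy--Schwarz inequality, we get
$$\eps\|f\|_2^2\le\frac12\int_{Q_J}\int_\Omega|f(xs)^2-f(x)^2|\dd\mu(x)\dd s\le\sqrt{2\langle(1-P_J)f,f\rangle}\;\|f\|_2.$$
Thus $\langle P_Jf,f\rangle\le\theta\|f\|_2^2$, with $\theta=1-\eps^2/2$. Since $|\langle P_Jf,f\rangle|\le\langle P_J|f|,|f|\rangle$ for all $f$, the compression of $P_J$ to $L^2(\Omega\setminus\Omega_{r_0+2})$ has norm at most $\theta$. Finally, if $f$ vanishes on $\Omega_{r_0+3}$, then $P_Jf$ vanishes on $\Omega_{r_0+2}$.
\end{proof}

\subsection{Expansion implies recurrence}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
For $J$ large and $r\ge r_0+3$ we have $\one_{\{h>r+1\}}\le P_J\one_{\{h>r\}}$. Lemma~\ref{lem:gap} gives $\mu(h>r+1)\le\theta^2\mu(h>r)$. Fix $\lambda$ with $1<\lambda<\theta^{-1}$; then $\lambda^h\in L^2(\Omega)$. Choose an integer $L$ with $\theta^La\le1$.

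Let $x=og$. By Lemma~\ref{lem:density}, if $s$ is uniform in $Q$, then the law of $xs$ has a density $f_x\le a^{h(x)+1}$. Put $t'=t+(1,\dots,1)$. The heights of $xw(t)$ and $xw(t')$ differ by at most $1$, and the law of $xw(t')$ has density $\prod_iP_{\{i\}}^{t_i}f_x$. Hence
\begin{equation}\label{eq:CS}
\EE\,\lambda^{h(gw(t))}\le\lambda\,\|\lambda^h\|_2\,\Bigl\|\prod_iP_{\{i\}}^{t_i}f_x\Bigr\|_2.
\end{equation}
The last norm is at most $a^{h(x)+1}$, which proves (i).

In case (ii) there is a large set $J$ with $t_j\ge Lh(x)$ for all $j\in J$. The last norm in \eqref{eq:CS} is then at most $\|P_J^{Lh(x)}f_x\|_2$. For each $m$, the function $P_J^mf_x$ is the density of a point $ys$, where $y$ is random and $s$ is uniform in $Q$ and independent of $y$. Only points $y$ of height at most $r_0+4$ contribute to this density on $\Omega_{r_0+3}$, so it is at most $a^{r_0+5}$ there. Splitting it along $\Omega_{r_0+3}$ and using Lemma~\ref{lem:gap}, we find
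$$\|P_J^{m+1}f_x\|_2\le\theta\,\|P_J^mf_x\|_2+a^{r_0+5}.$$
Therefore
$$\|P_J^{Lh(x)}f_x\|_2\le\theta^{Lh(x)}a^{h(x)+1}+\frac{a^{r_0+5}}{1-\theta}\le a+\frac{a^{r_0+5}}{1-\theta},$$
and (ii) follows from \eqref{eq:CS}.
\end{proof}

\end{document}
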